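# Castelnuovo–Mumford regularity and degree bounds for ideals over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two doubly exponential degree bounds for ideals of $\mathbb Z[X_1,\dots,X_N]$, one for the membership problem and one for Gröbner bases. Both have the same order in $N$ as the optimal bounds over a field, and the first is linear in the height of the generators.

## Introduction

Let $\mathfrak a=(f_1,\dots,f_s)$ be an ideal of $\mathbb Z[X_1,\dots,X_N]$. Assume that the $f_i$ have degree at most $d$ and coefficients of absolute value at most $2^h$, where $N,d\ge1$ and $h\ge0$ are integers. The problem of deciding membership in $\mathfrak a$, and of finding a distinguished basis for it, goes back to Kronecker. Its quantitative form asks how large the degrees must be in a representation $f_0=\sum g_if_i$ and in a Gröbner basis of $\mathfrak a$.

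Over a field both answers have the form $(2d)^{2^{O(N)}}$, by the work of Hermann [He] and Dubé [D]. The examples of Mayr and Meyer [MM] show that this order is correct. Over $\mathbb Z$ the degrees also depend on $h$, and their true order has remained open. Gallo and Mishra [GM] analysed the construction of Gröbner bases and obtained bounds which are primitive recursive for each fixed $N$, but not uniformly in $N$. For the membership problem, Aschenbrenner [A1] proved
$$\deg g_i\le (2d)^{2^{O(N\log (N+1))}}(h+1)^{2N+1},$$
where $d$ and $h$ must also bound the degree and the height of $f_0$. We know of no better general bound for membership, and of no earlier doubly exponential bound for Gröbner bases over $\mathbb Z$.

In Section 2 we settle the order of the first bound. Theorem 2.1 says that one can take
$$\deg g_i\le \deg f_0+(2d)^{20^{N+1}}(h+1).$$
Here $20^{N+1}$ cannot be replaced by $2^{o(N)}$, and $h+1$ cannot be replaced by $o(h)$. We also obtain an explicit bound for syzygies over all Prüfer domains. The existence of such a bound was proved non-constructively in [A2].

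The main work is in Section 3. There we show that, for every monomial order, $\mathfrak a$ has a strong Gröbner basis of degree at most
$$(2d)^{100^{N+1}}(h+1)^{5^{N+1}}$$
(Theorem 3.1). This has the following consequence.

**Corollary 3.2.** *A strong Gröbner basis of $\mathfrak a$ can be computed with $s^{O(1)}(2d(h+1))^{2^{O(N)}}$ bit operations and comparisons of monomials.*

The method is taken from Hoa and Hyry [HH]. They bound the regularity of deficiency modules without using a presentation of these modules. Instead they bound the regularity index, estimate the Hilbert polynomial by interpolation, and pass to generic hyperplane sections. We apply this scheme to other modules whose relations are unknown, namely the reduction of an ideal modulo $p$ and the $p$-adic layers of its ideal of leading terms. The new point is that the regularity index of the sum of all these layers is bounded independently of $h$ and $p$, although its regularity is not.

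Section 1 contains the required facts over a field. Section 4 gives the examples showing how far the bounds are sharp.

## 1. Preliminaries

Throughout the paper $n=N+1$. In this section $R=k[x_0,\dots,x_N]$ is a standard graded polynomial ring over a field, $\mathfrak m$ is its graded maximal ideal, and $M$ is a finitely generated graded $R$-module. Write $\operatorname{end}(M)=\sup\{t\mid M_t\ne0\}$ and $\overline M=M/H^0_{\mathfrak m}(M)$. Recall that
$$\operatorname{reg}M=\max_i\{\operatorname{end}H^i_{\mathfrak m}(M)+i\}=\max_i\{\operatorname{end}\operatorname{Tor}_i^R(M,k)-i\}.$$
Thus $\operatorname{reg}M=\max\{\operatorname{reg}\overline M,\operatorname{end}H^0_{\mathfrak m}(M)\}$, and $\operatorname{reg}M/zM=\operatorname{reg}M$ if $z$ is a linear non-zerodivisor on $M$.

Let $H_M$ and $P_M$ be the Hilbert function and the Hilbert polynomial. The *regularity index* of $M$ is
$$\operatorname{ri}(M)=\sup\{t\mid H_M(t)\ne P_M(t)\}.$$
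By the Grothendieck–Serre formula, $H_M(t)=P_M(t)$ for $t>\operatorname{reg}M$. If $M=\overline M$, this holds for $t\ge\operatorname{reg}M$. For a numerical function $\psi$ we put $\nabla\psi(t)=\psi(t)-\psi(t-1)$.

**Lemma 1.1** ([CS]). *If $\mathfrak b\subset R$ is generated by forms of degree at most $d$, then $\operatorname{reg}\mathfrak b\le(2d)^{2^{n-2}}$.*

The next result is the form of the argument of [HH, Section 3] that we need. Its inductive step is due to Mumford [Mu, Lecture 14], and related bounds can be found in [Go] and [Ho]. We include a proof because the size of the exponent matters.

**Proposition 1.2.** *Let $B\ge\max\{8,n\}$ be an integer. Assume that $M$ is generated by at most $B$ elements, of degrees between $0$ and $B$, and that $\operatorname{ri}(M)<B$. Then*
$$\operatorname{reg}M<B^{5^n}.$$

*Proof.* We may assume that $k$ is infinite. Put $P=P_M$, and let $\Delta$ be the forward difference operator. For $B\le t<B+n$ we have $0\le P(t)=H_M(t)\le B(2B)^{n-1}$. Hence $|\Delta^jP(B)|\le2^jB(2B)^{n-1}$ for $j<n$. Newton's interpolation formula gives, for $0\le i<n$,
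$$\nabla^iP(-1)=\sum_{j=i}^{n-1}(-1)^{j-i}\binom{B+j}{j-i}\Delta^jP(B).$$
Therefore
$$|\nabla^iP(-1)|<2^nB(2B)^{2n-2}<B^{3n}.\tag{1}$$

Let $M^{(0)}=\overline M$ and $M^{(i+1)}=\overline{M^{(i)}/z_iM^{(i)}}$, where $z_i$ is a linear non-zerodivisor on $M^{(i)}$. The Hilbert polynomial of $M^{(i)}$ is $\nabla^iP$. In particular $M^{(n)}=0$. Set
$$\varepsilon_i=P_{M^{(i)}}-H_{M^{(i)}},\qquad q_i=B^{3n2^{n-i}}-1.$$
We show by descending induction on $i$ that
$$\operatorname{reg}M^{(i)}\le q_i\quad\text{and}\quad\varepsilon_i(t)\le q_i\ \text{ for all }t\ge0.$$

This is clear for $i=n$. Let $i<n$ and $q=q_{i+1}$, so that $q_i=q^2+2q$. Put $C=M^{(i)}/z_iM^{(i)}$ and $W=H^0_{\mathfrak m}(C)$. Then
$$\varepsilon_i(t)-\varepsilon_i(t-1)=\varepsilon_{i+1}(t)-H_W(t).\tag{2}$$
We have $\varepsilon_{i+1}(t)=0$ for $t\ge q$, and $\varepsilon_i(-1)\le q$ by (1). Summing (2) from $0$ to $t$ gives $\varepsilon_i(t)\le q+q^2$. Summing it over all $t>q$ gives
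$$\sum_{t>q}H_W(t)=\varepsilon_i(q)\le q+q^2 .$$
The exact sequence $0\to W\to C\to M^{(i+1)}\to0$ shows that $W$ is generated in degrees at most $q+1$. So $W_t\ne0$ whenever $q<t\le\operatorname{end}W$. It follows that $\operatorname{end}W\le q^2+2q$, and hence $\operatorname{reg}M^{(i)}=\operatorname{reg}C\le q_i$. This completes the induction.

Finally, for $t\ge q_0$ both $H_M(t)$ and $H_{\overline M}(t)$ equal $P(t)$, so $H^0_{\mathfrak m}(M)_t=0$. Thus $\operatorname{reg}M\le q_0$. Since $3n2^n\le5^n$ for $n\ge2$, the assertion follows. $\square$

From now on we use the notation
$$D=(2d)^{10^n}.$$

**Lemma 1.3.** *Let $K$ be any field and let $\mathfrak b\subseteq K[x_0,\dots,x_N]$ be generated by forms of degree $d$. Let $M=F/U$, where $F=R$ or $F=R(-d)^r$ with $r\le(2d)^N$. Assume that $M$ has the Hilbert function of $\mathfrak b$ or of $K[x_0,\dots,x_N]/\mathfrak b$. Then*

(i) *$\operatorname{reg}M<D$, and $U$ is generated in degrees at most $D$;*

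(ii) *every element of $M$ killed by a power of $x_0$ is killed by $x_0^D$.*

*Proof.* (i) By Lemma 1.1, Proposition 1.2 applies with $B=(2d)^{2^n}$.

(ii) Take the reverse lexicographic order on $F$ with $x_0$ as the last variable. Part (i) also applies to $F/\operatorname{in}(U)$, so $\operatorname{in}(U)$ is generated in degrees at most $D$. By [E, Proposition 15.12] we have $\operatorname{in}(U:x_0^j)=\operatorname{in}(U):x_0^j$ for all $j$. The right hand side is constant for $j\ge D$. Hence so is the increasing sequence $U:x_0^j$. $\square$

## 2. Comparison with the generic fibre

The aim of this section is the following theorem. It imposes no condition on the coefficients of $f_0$.

**Theorem 2.1.** *Every nonzero $f_0\in\mathfrak a$ has a representation $f_0=\sum g_if_i$ with $g_i\in\mathbb Z[X_1,\dots,X_N]$ and*
$$\deg g_i\le\deg f_0+(2d)^{20^n}(h+1).$$

We first allow the $f_i$ to have coefficients in any domain $A$. Put
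$$S=A[x_0,\dots,x_N],\qquad F_i=x_0^d\,f_i(x_1/x_0,\dots,x_N/x_0),\qquad I=(F_1,\dots,F_s).$$
Let $K$ be the fraction field of $A$. Let $I_K$ be the extension of $I$ to $K[x_0,\dots,x_N]$, and let $\widetilde I=I_K\cap S$. Then $T=\widetilde I/I$ is the $A$-torsion submodule of $S/I$.

**Lemma 2.2.** *Let $A$ be a valuation domain with residue field $k$. Then the modules $I\otimes_Ak$ and $(S/\widetilde I)\otimes_Ak$ satisfy the hypotheses of Lemma 1.3 with $\mathfrak b=I_K$. Moreover, $\widetilde I$ is generated in degrees at most $D$.*

*Proof.* The $A$-modules $I_t$ and $(S/\widetilde I)_t$ are finitely generated and torsion-free, hence free. So tensoring them with $k$ or with $K$ gives vector spaces of the same dimension. The module $I\otimes k$ is generated by its component of degree $d$, which has dimension at most $\binom{d+N}{N}\le(2d)^N$. This proves the first statement.

Each $\widetilde I_t$ is a direct summand of $S_t$. Hence $\widetilde I\otimes k$ is the kernel of $S\otimes k\to(S/\widetilde I)\otimes k$, and it is generated in degrees at most $D$ by Lemma 1.3 (i). Now apply Nakayama's lemma in each degree. $\square$

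The same argument gives an effective version of [A2, Theorem A].

**Proposition 2.3.** *Let $A$ be a Prüfer domain, and let $f_1,\dots,f_s\in A[X_1,\dots,X_N]$ have degree at most $d$. Then the solutions of $\sum y_if_i=0$ are generated by solutions of degree at most $(2d)^{10^{N+1}}$.*

*Proof.* The assertion can be checked at the maximal ideals of $A$. So let $A$ be a valuation domain. Some of the $F_i$ form a basis of $I_d$, and the others are eliminated by constant syzygies. We may therefore assume that $s\le(2d)^N$. The sequence
$$0\to Z\to S(-d)^s\to I\to0$$
defining the syzygy module $Z$ splits over $A$ in each degree. By Lemmas 2.2 and 1.3 (i), $Z\otimes k$ is generated in degrees at most $D$. By Nakayama's lemma, so is $Z$. Now set $x_0=1$. $\square$

We return to $A=\mathbb Z$ and put
$$E=D^{2n-1}(h+1).$$
Since $2n\le2^n$, we have
$$DE\le(2d)^{20^n}(h+1).\tag{3}$$
Let $\mathcal M_t$ be the matrix whose columns are the coefficient vectors of the products $mF_i$, where $m$ runs over the monomials of degree $t-d$. Its columns span $I_t$.

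**Lemma 2.4.** *For $t\le D$, every minor of $\mathcal M_t$ has absolute value less than $2^E$. In particular, a nonzero minor has $p$-adic valuation less than $E$ for every prime $p$.*

*Proof.* A minor has size $\rho\le(D+1)^N$, and its absolute value is at most $\rho!\,2^{h\rho}<2^{\rho^2(h+1)}$. Since $D\ge\max\{2N,3\}$, we have $\rho^2\le(D+1)^{2N}\le D^{2N+1}$. $\square$

**Proof of Theorem 2.1.** For a finitely generated $S$-module $Y$, let $\kappa(Y)$ be the least $j$ such that $x_0^j$ kills every element of $Y$ that is killed by some power of $x_0$. For a submodule $Y'\subseteq Y$ one has
$$\kappa(Y')\le\kappa(Y)\le\kappa(Y')+\kappa(Y/Y').\tag{4}$$
We claim that $\kappa(S/I)\le DE$. It suffices to prove this after replacing $\mathbb Z$ by $\mathbb Z_{(p)}$, for every prime $p$.

By the Smith normal form, the length of $T_t$ is the least valuation of a minor of $\mathcal M_t$ of size $\operatorname{rank}I_t$. By Lemma 2.4, $p^{E-1}T_t=0$ for $t\le D$. Since $T$ is generated in degrees at most $D$ by Lemma 2.2, we get $p^{E-1}T=0$.

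Filter $T$ by the submodules $0:_Tp^j$, $0\le j\le E-1$. Multiplication by $p^{j-1}$ embeds $(0:_Tp^j)/(0:_Tp^{j-1})$ into
$$0:_Tp=(I:p)/I\cong(I\cap pS)/pI\subseteq I/pI .$$
By Lemmas 2.2 and 1.3 (ii), $\kappa(I/pI)\le D$. Hence $\kappa(T)\le(E-1)D$ by (4).

The module $S/\widetilde I$ embeds into $\mathbb Q[x_0,\dots,x_N]/I_{\mathbb Q}$, so $\kappa(S/\widetilde I)\le D$ by Lemma 1.3 (ii). Another application of (4) proves the claim.

Now work over $\mathbb Z$ again, and let $F_0$ be the homogenization of $f_0$. Since $f_0\in\mathfrak a$, some power of $x_0$ multiplies $F_0$ into $I$. By the claim, $x_0^{DE}F_0=\sum G_iF_i$ with forms $G_i$ of degree $\deg f_0+DE-d$. Set $x_0=1$ and use (3). $\square$

**Remark 2.5.** The same proof works over the ring of integers of a number field of degree $e$, provided that all conjugates of the coefficients of the $f_i$ have absolute value at most $2^h$. Taking norms in Lemma 2.4 bounds all valuations by $eE$. So Theorem 2.1 holds with $e(h+1)$ in place of $h+1$.

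## 3. Gröbner bases over the integers

Fix a monomial order $<$. Leading terms are always taken with their coefficients. A finite subset $\mathcal G\subset\mathfrak a$ is a *strong Gröbner basis* if the leading term of every nonzero element of $\mathfrak a$ is divisible by the leading term of some member of $\mathcal G$.

**Theorem 3.1.** *Put $G=(2d)^{100^n}(h+1)^{5^n}$. For every monomial order, $\mathfrak a$ has a strong Gröbner basis whose elements have degree at most $G$ and are of the form $\sum g_if_i$ with $\deg g_i\le G$.*

Over a field one uses that an ideal and its initial ideal have the same Hilbert function (see [D]). Over $\mathbb Z$ the quotient by the leading terms can have torsion even when the quotient by the ideal has none, so this comparison is not available. We replace it by an integral formula for the length of that torsion.

**Proof of Theorem 3.1.** Order the monomials of $S$ first by degree, and then by comparing their images under $x_0=1$. Every element of $\mathfrak a$ is the image of a form in $I$, and setting $x_0=1$ preserves the leading terms of forms. So it suffices to find a strong Gröbner basis of $I$ consisting of forms of degree at most $G$.

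For a monomial $m$, consider the coefficients of $m$ in those forms of $I$ which involve no monomial larger than $m$. They make up an ideal of $\mathbb Z$. Let $c(m)\ge0$ be its generator. If $m'$ divides $m$, then $c(m)$ divides $c(m')$.

The main part of the proof is local, and we split it into five claims. Fix a prime $p$, with valuation $v$. In these claims $S$, $I$, $\widetilde I$ and $T$ are taken over $V=\mathbb Z_{(p)}$, and $R=\mathbb F_p[x_0,\dots,x_N]$. Put $a(m)=v(c(m))\in\mathbb N\cup\{\infty\}$, and define monomial ideals of $R$ by
$$J^{(j)}=(m\mid a(m)\le j),\qquad J=(m\mid a(m)<\infty).$$
For a monomial ideal $L$, let $[L]_t$ be its set of monomials of degree $t$. Set
$$\lambda(t)=\sum_{m\in[J]_t}a(m).$$

Let $P$ be a set of $\operatorname{rank}I_t$ monomials of degree $t$. Write $\delta_P$ for the maximal minor, with rows indexed by $P$, of the coefficient matrix of a fixed $V$-basis of $I_t$. Its valuation does not depend on the basis. The module $I_t$ has an echelon basis, with leading terms $p^{a(m)}m$ for $m\in[J]_t$. This basis and the Smith normal form give, respectively,
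$$v(\delta_{[J]_t})=\lambda(t),\qquad\min_Pv(\delta_P)=\ell(T_t).\tag{5}$$

**Claim 1.** *The ideal $J$ is generated in degrees at most $D$, and $a(m)<E$ for every monomial $m\in J$.*

*Proof.* The monomials of $J$ are the leading monomials of $I_{\mathbb Q}$. So $J$ has the Hilbert function of $I_{\mathbb Q}$, and Lemma 1.3 (i) gives the first statement.

Let $t\le D$. The columns of $\mathcal M_t$ span $I_t$. Hence some maximal minor of the submatrix with rows $[J]_t$ is nonzero, and each such minor is a $V$-multiple of $\delta_{[J]_t}$. By (5) and Lemma 2.4, $\lambda(t)<E$. Thus $a(m)<E$ for the generators of $J$, and therefore for all their multiples. $\square$

**Claim 2.** *We have $\nabla^n\ell(T_t)=0$ for $t\ge D+n$.*

*Proof.* Let $Y$ be $I$ or $S/\widetilde I$. The degree $t$ part of the Koszul complex of $x_0,\dots,x_N$ on $Y$ is a bounded complex of finite free $V$-modules. By Lemmas 2.2 and 1.3 (i), $\operatorname{reg}(Y/pY)<D$. So for $t\ge D+n$ this complex is exact modulo $p$, and hence exact. The Koszul complex on $S$ is also exact in these degrees. The sequences
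$$0\to I\to S\to S/I\to0,\qquad0\to T\to S/I\to S/\widetilde I\to0$$
now show that the Koszul complex on $T$ is exact in degree $t$. The alternating sum of the lengths of its terms is $\nabla^n\ell(T_t)$. $\square$

To compare the two quantities in (5), we interpolate between them. Let $w\in\mathbb Z^n$ be a weight vector. Write $w(m)$ for the weight of a monomial and $w(P)=\sum_{m\in P}w(m)$. For real $\theta\ge0$ put
$$\varphi_t(\theta)=\min\{v(\delta_P)-\theta\,w(P)\mid\delta_P\ne0\}.$$

Define the *value* of a nonzero term $\gamma m$ to be $v(\gamma)-\theta w(m)$. The *$\theta$-leading monomial* of a nonzero form over $\mathbb Q$ is the largest monomial among its terms of least value. This notion is compatible with multiplication by monomials. So the $\theta$-leading monomials of the forms in $I_{\mathbb Q}$ are the monomials of an ideal $L^\theta\subseteq R$.

These are the initial ideals for a valued field studied in [CM] and [MS, Sections 2.4–2.5]. The next claim is essentially contained there, and it extends the theory of state polytopes [BM].

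**Claim 3.** *The ideal $L^\theta$ has the Hilbert function of $I_{\mathbb Q}$, and the minimum defining $\varphi_t(\theta)$ is attained at $P=[L^\theta]_t$.*

*Proof.* Number the monomials of degree $t$ in increasing order. Among the sets attaining the minimum, choose $P$ with the largest sum of numbers. By Cramer's rule, $(I_{\mathbb Q})_t$ has a basis
$$b_m=m+\sum_{m'\notin P}\pm\frac{\delta_{(P\setminus\{m\})\cup\{m'\}}}{\delta_P}\,m',\qquad m\in P .$$
By the choice of $P$, the term of $b_m$ at $m'$ has value at least $-\theta w(m)$, and equality forces $m'<m$. So $m$ is the $\theta$-leading monomial of $b_m$.

Now let $b=\sum\gamma_mb_m\ne0$, and let $\mu$ be the least value of the terms $\gamma_mm$ with $m\in P$. These are terms of $b$. A term of $b$ at $m'\notin P$ has value at least $\mu$. Equality forces $m'<m$ for some $m\in P$ such that $\gamma_mm$ has value $\mu$. Hence the $\theta$-leading monomial of $b$ lies in $P$. This proves $[L^\theta]_t=P$. $\square$

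**Claim 4.** *The function $\lambda(t)$ agrees with a polynomial for all $t\ge nD$.*

*Proof.* Fix $t_0\ge nD+n+1$. We must show that $\nabla^{n+1}\lambda(t_0)=0$. Choose $w$ such that $m>m'$ implies $w(m)>w(m')$ for all monomials of degree at most $t_0$. Such a vector exists because only finitely many monomials are involved.

Let $t\le t_0$. If $\delta_P\ne0$, the echelon basis of $I_t$ yields a bijection $m\mapsto m'$ from $[J]_t$ to $P$ with $m'\le m$. So $[J]_t$ is the unique set of largest weight among those with $\delta_P\ne0$. By (5), there is a number $\theta_1$ such that
$$\varphi_t(0)=\ell(T_t),\qquad\varphi_t(\theta_1)=\lambda(t)-\theta_1w([J]_t)\qquad\text{for all }t\le t_0 .$$
The function $\varphi_t$ is a minimum of finitely many affine functions. By Claim 3 its derivative, where it exists, equals $-w([L^\theta]_t)$. Therefore
$$\lambda(t)=\ell(T_t)+\int_0^{\theta_1}\big(w([J]_t)-w([L^\theta]_t)\big)\,d\theta\qquad(t\le t_0).\tag{6}$$

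By Claim 3 and Lemma 1.3 (i), every $L^\theta$ is generated in degrees at most $D$. The same holds for $J$. Let $L$ be any monomial ideal with this property. By inclusion–exclusion, $w([L]_t)$ is an integral linear combination of functions $w([(m)]_t)$, where $m$ is a least common multiple of generators of $L$. Such an $m$ has degree $e\le nD$. For $t\ge e$,
$$w([(m)]_t)=\Big(w(m)+(t-e)\,\frac{w_0+\dots+w_N}{n}\Big)\binom{t-e+n-1}{n-1}.$$
So $w([L]_t)$ is a polynomial in $t$ of degree at most $n$ for $t\ge nD$.

Apply $\nabla^{n+1}$ to (6) at $t=t_0$. The integrand becomes zero for every $\theta$, and the first term becomes zero by Claim 2. $\square$

**Claim 5.** *Every $J^{(j)}$ is generated in degrees at most $E^{5^n}$.*

*Proof.* By Claim 1, $J^{(j)}=J$ for $j\ge E-1$. So it suffices to consider the summands of
$$M=\bigoplus_{j=0}^{E-1}R/J^{(j)}.$$
A monomial outside $J$ is nonzero in all $E$ summands. A monomial $m\in J$ is nonzero in exactly $a(m)$ of them. Hence
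$$H_M(t)=E\,H_{R/J}(t)+\lambda(t).$$
Since $\operatorname{reg}R/J<D$, Claim 4 gives $\operatorname{ri}(M)<nD\le E$. The module $M$ is generated by at most $E$ elements of degree zero. Proposition 1.2, with $B=E$, yields $\operatorname{reg}M<E^{5^n}$, and the claim follows. $\square$

We now finish the proof over $\mathbb Z$. Put $Q=E^{5^n}$, a number which does not depend on $p$. Let $m$ be a monomial with $c(m)\ne0$, and let
$$m^*=\gcd\big(m,(x_0\cdots x_N)^Q\big).$$
For every prime $p$, Claim 5 provides a divisor $m'$ of $m$ with $\deg m'\le Q$ and $v(c(m'))\le v(c(m))$. This $m'$ divides $m^*$, so $v(c(m^*))\le v(c(m))$. Since $c(m)$ divides $c(m^*)$, we obtain $c(m^*)=c(m)$.

For each monomial $u$ of degree at most $nQ$ with $c(u)\ne0$, choose a form in $I$ with leading term $c(u)u$. We have just seen that these forms are a strong Gröbner basis of $I$. Finally, $nQ\le(DE)^{5^n}\le G$ by (3). $\square$

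**Corollary 3.2.** *A strong Gröbner basis of $\mathfrak a$ can be computed with $s^{O(1)}(2d(h+1))^{2^{O(N)}}$ bit operations and comparisons of monomials.*

*Proof.* Let $\Lambda\subset\mathfrak a$ be the lattice spanned by the products $mf_i$ with $\deg m\le G$. By Theorem 3.1 it contains a strong Gröbner basis. Take a basis of $\Lambda$ with distinct leading monomials. The leading term of any nonzero element of $\Lambda$ is an integer multiple of the leading term of one of its members. So this basis is itself a strong Gröbner basis.

It is obtained from the Hermite normal form of an integer matrix with at most $(G+d+1)^N$ rows, at most $s(G+1)^N$ columns, and entries of absolute value at most $2^h$. Hermite normal forms can be computed in polynomial time [KB]. $\square$

**Remark 3.3.** The reduced strong Gröbner basis also has doubly exponential degree. It arises from a subset of the basis $\mathcal G$ of Theorem 3.1 by changing signs and reducing the non-leading terms by $\mathcal G$.

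Consider the real weights $w$ with all $w_i\ge1$ for which the leading monomial of each $g\in\mathcal G$ outweighs its other monomials by at least $1$. They form a nonempty polyhedron with a vertex. By Cramer's rule, the coordinates of a vertex are at most $N!\,G^N$. Reduction does not increase the weight, so all resulting degrees are at most $N!\,G^{N+1}$.

## 4. Examples

We conclude by examining the dependence of the bounds on $N$ and on $h$.

**1.** The Mayr–Meyer construction [MM] gives a constant $\gamma>0$ with the following property. For all large $N$ and $d$ there are differences of monomials $f_0,\dots,f_s$ of degree at most $d$ such that $f_0\in(f_1,\dots,f_s)$ over $\mathbb Q$, but every representation has some $\deg g_i\ge d^{2^{\gamma N}}$. For differences of monomials, membership over $\mathbb Q$ and over $\mathbb Z$ are equivalent, since both are witnessed by a telescoping sum. Here $h=0$. Thus the exponent $20^n$ in Theorem 2.1 cannot be replaced by $2^{o(N)}$.

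The same kind of ideal gives a doubly exponential lower bound for Gröbner bases over $\mathbb Q$ [Hu]. A strong Gröbner basis over $\mathbb Z$ is a Gröbner basis over $\mathbb Q$. So the order in $N$ in Theorem 3.1 is optimal as well.

**2.** The necessity of some dependence on $h$ was observed in [A1, Section 6]. The following variant shows that it is at least linear. Let $r,h\ge1$, and put $e=hd^{\,r}$ and
$$\mathfrak c=(X_1-2^h,\ X_2-X_1^d,\ \dots,\ X_r-X_{r-1}^d,\ X_r^d).$$
Then $\mathbb Z[X_1,\dots,X_r]/\mathfrak c=\mathbb Z/2^e$. In $(\mathbb Z/2^e)[Y]$ the element $1-2Y$ is a unit, and its inverse $\sum_{j<e}(2Y)^j$ has degree $e-1$. Hence $1\in\mathfrak c+(1-2Y)$, and in every representation of $1$ the multiplier of $1-2Y$ has degree at least $hd^{\,r}-1$. So the factor $h+1$ in Theorem 2.1 cannot be replaced by $o(h)$, even for fixed $N$ and $d$.

**3.** With the same notation, let $\mathfrak a=\mathfrak c+(Z-2Y)$. Take a lexicographic order in which $Z$ is the smallest variable. Since $Z^e\in\mathfrak a$, a strong Gröbner basis contains, up to sign, a monic polynomial in $Z$ of some degree $j$. Its image in $(\mathbb Z/2^e)[Y]$ is zero, and the coefficient of $Y^j$ in this image is $2^j$. Thus $j\ge hd^{\,r}$.

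This shows that the degrees in Theorem 3.1 must grow at least linearly with $h$. We do not know the best exponent of $h+1$ in that theorem.
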